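# Exact Rate and Limit Distribution of Profile Estimators in Binary Choice and Monotone Single Index Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the asymptotic distribution of Cosslett's (1983) maximum likelihood estimator for the binary choice model with unknown error distribution, and of the least squares estimator for the monotone single index model. Both were known to converge at least at the cube-root rate, and it has been an open question whether they are root-$n$ consistent. We prove that they are not. Under smoothness conditions that cover the probit and logit links, the exact rate is $n^{-4/9}$. The limit is the maximizer of a Gaussian process with quadratic drift, and it is a multiple of Chernoff's distribution when there is one free coefficient. The profile likelihood ratio statistic diverges at the rate $n^{1/9}$. The proof writes the criterion as a mixture of binary quantile regression criteria and orthogonalizes each one by density-weighted partialling out.

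## 1 Introduction

In discrete choice and survival analysis, an outcome is often assumed to depend on the covariates through one linear index and an unknown monotone link:
$$
\mathrm E[y\mid x,z]=F_0(x+z'\beta_0).
$$
For binary $y$, this is the binary choice model with unknown error distribution $F_0$, or equivalently the linear regression model with current status data. For general $y$, it is the monotone single index model. The most direct estimator of $\beta_0$ maximizes the likelihood, or minimizes the sum of squares, jointly over $\beta$ and all nondecreasing links. It involves no tuning parameter.

Cosslett [8] introduced the likelihood version and proved its consistency. Its exact rate and limit distribution have remained unknown, as have those of the least squares version. The question whether they are root-$n$ consistent is discussed in [2, 3, 13, 22]. We answer it in the negative and identify the limit.

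The difficulty is that the fitted link is a step function with error of order $n^{-1/3}$. Its overfitting adds a term of order $n^{1/3}$ to the criterion, which is much larger than the variation that locates the maximizer. We isolate this term with a projection resembling the one that Belloni, Chernozhukov and Kato [5] use for high-dimensional quantile regression. They show that a density-weighted projection makes a non-smooth criterion insensitive to first-order errors in a slowly estimated nuisance parameter, and that joint optimization can carry out this projection implicitly. Our criterion is an integral of binary quantile regression criteria, each with its own nuisance threshold. After the projection, the mean of the overfitting term is free of $\beta$ up to a polylogarithmic error. Its random fluctuation remains, and this determines the limit.

For either estimator $\hat\beta$ we prove that
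$$
n^{4/9}(\hat\beta-\beta_0)\rightsquigarrow \arg\max_h\{\mathbb Z(h)-h'Vh/2\},
$$
where $\mathbb Z$ is a nondegenerate Gaussian process and $V$ is positive definite. The limit has no atoms, so the rate is exact. It also follows that likelihood ratio confidence regions with chi-squared critical values have coverage tending to zero.

To our knowledge, the best earlier guarantee is the rate $n^{-1/3}$. It was obtained in [22] for maximum likelihood, and in [2] for least squares, with logarithmic factors when the covariates are unbounded. The exponent $9/20$ was conjectured for least squares in [26]; see the discussion in [2]. Other estimators do attain the root-$n$ rate, by kernel smoothing [15, 19], penalization [22], or solving a score equation in place of the maximization [4, 13]. The slower rate found here is therefore a property of the estimators and not a limitation of the model.

Several of our tools come from earlier work. The mixture representation of a loss is due to [25], and its connection with isotonic regression is developed in [17]. Each component of the mixture is a maximum score criterion [20], whose cube-root behavior is analyzed in [18]. Strong approximation and blocking are used in [10, 14] for global errors of monotone estimators. The Bessel description of Brownian motion near its maximum is used in [1] for discretization errors. The additional step needed here is a sharp analysis of how an isotonic fit responds to a small random rearrangement of its design points.

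**Notation.** The Euclidean norm is $\|\cdot\|$, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable. We write $\rightsquigarrow$ for weak convergence and set $\langle u\rangle=2+|u|$. Positive constants $c,C$ may depend on the model and on a moment order, but not on $n$.

## 2 Setting

We observe i.i.d. vectors $(y_i,x_i,z_i)\in\mathbb R\times\mathbb R\times\mathbb R^p$, $i=1,\dots,n$, with $p\ge1$ fixed and
$$
y_i=F_0(u_i)+\epsilon_i,\quad u_i=x_i+z_i'\beta_0,\quad \mathrm E[\epsilon_i\mid x_i,z_i]=0,\quad \mathrm E[\epsilon_i^2\mid x_i,z_i]=\sigma^2(u_i).
$$
The vector $\beta_0$ is an interior point of a compact set $\mathcal B$. Let $f(\cdot\mid z)$ and $f$ be the conditional and marginal densities of $u_i$. Let $g$ be the derivative of $F_0$, and put $\rho=g/\sigma^2$.

### 2.1 Methods

Maximum likelihood (ML) applies when $y_i\in\{0,1\}$ and uses $m(y,a)=y\log a+(1-y)\log(1-a)$, $a\in[0,1]$. Least squares (LS) uses $m(y,a)=-(y-a)^2/2$, $a\in\mathbb R$.

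**Algorithm 2.1** (Profile estimator.)

*Step 1.* For each $\beta$, compute $L_n(\beta)=\max_F\sum_{i=1}^n m(y_i,F(x_i+z_i'\beta))$ over nondecreasing $F$.

*Step 2.* Choose a measurable $\hat\beta\in\arg\max_{\beta\in\mathcal B}L_n(\beta)$.

A maximizer exists because $L_n$ takes finitely many values. Our results hold for every choice of maximizer.

### 2.2 Level Sets and Orthogonality

In both cases $\partial_a m(y,a)=(y-a)w(a)$, where $w(a)=1/\{a(1-a)\}$ for ML and $w=1$ for LS. Put $\omega=w(F_0)g$, so that $\omega=\rho$ for ML and $\omega=g$ for LS.

For each level $u$, define the density-weighted projection of $z_i$ on a constant, its residual, and the residual variance:
$$
\mu(u)=\arg\min_{\mu}\mathrm E[f(u\mid z_i)\|z_i-\mu\|^2],\qquad v_i(u)=z_i-\mu(u),\qquad \Sigma(u)=\mathrm{Var}(z_i\mid u_i=u).
$$
Thus $\mu(u)=\mathrm E[z_i\mid u_i=u]$, and
$$
\mathrm E[f(u\mid z_i)v_i(u)]=0. \tag{1}
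$$
With $\theta=\beta-\beta_0$, define
$$
\iota_i(u,s,\theta)=1\{u_i+v_i(u)'\theta>u+s\}-1\{u_i>u\},
$$
$$
S(u,s,\theta)=\sum_{i=1}^n\{y_i-F_0(u)\}\iota_i(u,s,\theta),\qquad H(u,\theta)=\max_{s\in\mathbb R}S(u,s,\theta).
$$
Lemma 1 in the Appendix gives the exact identity
$$
L_n(\beta_0+\theta)=\sum_{i=1}^n m(y_i,F_0(u_i))+\int H(u,\theta)\,\omega(u)\,du. \tag{2}
$$
The threshold $s$ is a nuisance parameter. Since it is maximized out, using $v_i(u)$ in place of $z_i$ does not change $H$. By (1), this parametrization has the orthogonality property $\partial_s\partial_\theta\mathrm E[S(u,s,\theta)]=0$ at $(s,\theta)=(0,0)$.

**Comment 2.1** (A heuristic for the exponent). Moving $\theta$ by $\delta$ sends about $n\delta$ observations across each threshold, so $H(u,\theta)$ fluctuates by $(n\delta)^{1/2}$. Levels more than $n^{-1/3}$ apart are nearly independent, so the integral in (2) fluctuates by $n^{1/3}\delta^{1/2}$. This balances the drift $n\delta^2$ at $\delta=n^{-4/9}$, where both are of order $n^{1/9}$. The usual linear score term is then only of order $n^{1/18}$.

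## 3 Theoretical Analysis

### 3.1 Regularity Conditions

We call a positive function $\varphi$ on $\mathbb R$ *regular* if $\log\varphi$ is locally Lipschitz and $|\partial_u\log\varphi(u)|\le C\langle u\rangle$ almost everywhere.

**Condition D.** *(i) The vector $z_i$ is bounded and has a nonsingular covariance matrix. (ii) Uniformly in $z$, the density $f(\cdot\mid z)$ is regular and $f(u\mid z)\le Ce^{-c|u|}$.*

Condition D allows discrete and continuous components in $z_i$. Part (ii) is a smooth version of the customary assumption that one regressor has full support. It holds when $x_i$ given $z_i$ is normal, logistic or Laplace, with bounded location and with scale bounded above and away from zero.

**Condition M.** *(i) The link $F_0$ is continuously differentiable, and $g$ and $\sigma^2$ are regular. Moreover, $\sigma^2\le C$ and $\langle u\rangle^{-C}\le\rho(u)\le\langle u\rangle^{C}$. (ii) $\mathrm E[|\epsilon_i|^3e^{|\epsilon_i|/C}\mid x_i,z_i]\le C\sigma^2(u_i)$. (iii) Almost surely, $y_i$ lies in the closure of the range of $F_0$.*

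In a binary choice model, $\sigma^2=F_0(1-F_0)$ and parts (ii) and (iii) are automatic. Part (i) holds for the logit link, where $\rho=1$, and for the probit link, where $\rho\asymp\langle u\rangle$. Condition M also holds with homoscedastic Gaussian errors and links such as $F_0(u)=u$ or $u+u^3$.

### 3.2 Main Results

We first define the constants in the limit. For a standard two-sided Brownian motion $B$, let
$$
\tau(a)=\arg\max_t\{B(t)-(t-a)^2\},\qquad \chi=\int\mathrm P\{\tau(a)=\tau(0)\}\,da.
$$
The variable $\tau(0)$ has Chernoff's distribution.

Let $\pi$ be a centered law on $\mathbb R$ with compact support. Let $\zeta$ be a continuous centered stationary Gaussian process with
$$
\mathrm{Cov}(\zeta(0),\zeta(t))=\iint(x-\tilde x-|t|)_+\,\pi(dx)\,\pi(d\tilde x).
$$
Let $\mathcal R$ be an independent two-sided Bessel(3) process, that is, the norm of a two-sided Brownian motion in $\mathbb R^3$. Set
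$$
\Psi_\pi=\sup_t\Big\{\zeta(t)-\int\mathcal R(t-x)\,\pi(dx)\Big\},\qquad \nu(\pi)=\mathrm E[\Psi_\pi^2].
$$
Finally, let $\pi_{u,h}$ be the law of $v_i(u)'h$ given $u_i=u$, and define
$$
V=\int f(u)g(u)\omega(u)\Sigma(u)\,du,\qquad
\kappa(h)=\chi\int\omega(u)^2\Big\{\frac{2f(u)\sigma^4(u)}{g(u)}\Big\}^{2/3}\nu(\pi_{u,h})\,du.
$$
For ML, $V$ is the efficient information matrix.

**Theorem 1.** *Suppose that Conditions D and M hold, and consider either ML or LS. Then $0<\kappa(h)\le C\|h\|$ for $h\ne0$, and $\kappa(th)=|t|\kappa(h)$. There is a continuous centered Gaussian process $\mathbb Z$ on $\mathbb R^p$ with $\mathbb Z(0)=0$ and $\mathrm{Var}\{\mathbb Z(h)-\mathbb Z(\tilde h)\}=\kappa(h-\tilde h)$. The process*
$$
\mathbb M(h)=\mathbb Z(h)-h'Vh/2
$$
*has an almost surely unique maximizer $h^*$, and jointly*
$$
n^{4/9}(\hat\beta-\beta_0)\rightsquigarrow h^*,\qquad n^{-1/9}\{L_n(\hat\beta)-L_n(\beta_0)\}\rightsquigarrow\mathbb M(h^*).
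$$
*The law of $h^*$ has no atoms, and $\mathbb M(h^*)>0$ almost surely.*

**Corollary 1 (Failure of Root-$n$ Inference).** *Under Conditions D and M the following hold.*

*(i) $\sqrt n\,\|\hat\beta-\beta_0\|\to\infty$ in probability.*

*(ii) For any fixed critical value $k$, the region $\{\beta:2[L_n(\hat\beta)-L_n(\beta)]\le k\}$ contains $\beta_0$ with probability tending to zero.*

*(iii) If $p=1$, then $n^{4/9}(\hat\beta-\beta_0)\rightsquigarrow\{4\kappa(1)/V^2\}^{1/3}\tau(0)$.*

In particular, the quadratic expansion of the profile likelihood that [21] establishes for regular problems fails here, although the efficient information is nonsingular. The loss relative to a root-$n$ estimator grows only like $n^{1/18}$, which is about $1.7$ at $n=10^4$. It is therefore hard to detect by simulation.

**Comment 3.1** (Scope). The results are for a fixed data-generating process and an index with full support. We do not treat compactly supported indices, which require a separate boundary analysis. The criterion is invariant to positive rescaling of the index, so the limit for the unit vector $(1,\hat\beta')'/(1+\|\hat\beta\|^2)^{1/2}$ follows by the delta method.

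---

# Supplementary Appendix

Section A states the intermediate results, and Section B derives the main results from them. Section C lists the known results that we use. Sections D, E and F prove the statements of Section A.

## Notation

We write $\Lambda$ for a deterministic factor $C(\log n)^C$ that may change between occurrences. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$, uniformly in any parameters on which it depends. The variables that we bound w.o.p. have moments of every order that grow at most polynomially in $n$. By the Cauchy–Schwarz inequality, these bounds therefore also hold in every $L^q$.

Put $T_n=\log^2 n$. Then $\max_{i\le 2n}(|u_i|\vee|\epsilon_i|)<T_n$ w.o.p. On $[-2T_n,2T_n]$, the functions $|F_0|,\rho,1/\rho,\omega$ are at most $\Lambda$. For regular $\varphi$, $|u|\le 2T_n$ and $|r|\le1/T_n$,
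$$
\varphi(u+r)\asymp\varphi(u),\qquad \varphi(u+r)=\varphi(u)\{1+O(T_n|r|)\}. \tag{3}
$$
This applies to $f(\cdot\mid z)$, $f$, $g$, $\sigma^2$, and their products and ratios. It also gives $\|\mu(u+r)-\mu(u)\|\le\Lambda|r|$.

Define
$$
N(u)=nf(u)\sigma^2(u),\qquad \mathcal U_n=\{u:N(u)>n^{1/4}\},
$$
so that $N\le Cn$ and $\mathcal U_n\subset[-C\log n,C\log n]$. We use three length scales:
$$
\delta_n=(\log n)^{C_0}n^{-1/3},\qquad b(u)=(\log n)^{C_1}N(u)^{-1/3},\qquad \lambda(u)=\{4/(N(u)\rho(u)^2)\}^{1/3}.
$$
The constant $C_0$ and then $C_1$ are chosen large in Lemma 2. With $C_z=2\sup\|z_i\|$, we may assume that $C_z\delta_n\le b(u)/2$ and $\lambda(u)\log n\le b(u)$ on $\mathcal U_n$. We drop the argument $u$ when it is clear.

## A Analysis of the Estimators

### A.1 Orthogonal Expansion of the Criterion

**Lemma 1** (Level decomposition). *Identity (2) holds for every $\theta$.*

Extend the data to an infinite i.i.d. sequence, and let $n^*$ be an independent Poisson variable with mean $n$. Define
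$$
\mathcal E(u,s,\theta)=\sum_{i\le n^*}\epsilon_i\iota_i(u,s,\theta),\qquad
K(u,\theta)=\sup_{|s|\le b(u)}\{\mathcal E(u,s,\theta)-N\rho s^2/2\},
$$
and let $Q(\theta)=\int_{\mathcal U_n}K(u,\theta)\omega(u)\,du$. This is the overfitting term.

**Lemma 2** (Expansion). *For sufficiently large $C_0$ and $C_1$, the following hold w.o.p.*

*(i) $L_n(\beta)-L_n(\beta_0)\le-n^{1/3}$ for all $\beta\in\mathcal B$ with $\|\beta-\beta_0\|>\delta_n$.*

*(ii) Uniformly over $\|\theta\|\le\delta_n$,*
$$
L_n(\beta_0+\theta)-L_n(\beta_0)=-n\theta'V\theta/2+Q(\theta)-Q(0)+O(\Lambda n^{1/12}).
$$

**Lemma 3** (Mean of the overfitting term). $\sup_{\|\theta\|\le\delta_n}|\mathrm EQ(\theta)-\mathrm EQ(0)|\le\Lambda$.

### A.2 Maxima of Rearranged Brownian Motion

Let $\pi$ be a centered law on $[-1,1]$, and let $\mathbb W$ be Gaussian white noise on $\mathbb R\times[-1,1]$ with intensity $dr\,\pi(dx)$. For $0\le\eta\le1$, put
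$$
B_\eta(t)=\int[1\{r+\eta x\le t\}-1\{r\le0\}]\,\mathbb W(dr,dx).
$$
Each $B_\eta-B_\eta(0)$ is a standard two-sided Brownian motion. Define
$$
X_{a,\eta}(t)=B_\eta(t)-(t-a)^2,\qquad D_\eta(a)=\max_tX_{a,\eta}(t)-\max_tX_{a,0}(t).
$$

**Lemma 4** (Effect of a small rearrangement).

*(i) The process $D_\eta$ is stationary with mean zero. With universal constants,*
$$
\|D_\eta(0)\|_4\le C\eta^{1/2},\qquad |\mathrm E[D_\eta(0)D_\eta(a)]|\le C\eta e^{-c|a|}.
$$

*(ii) For each $a$, as $\eta\downarrow0$,*
$$
\eta^{-1}\mathrm E[D_\eta(0)D_\eta(a)]\to\nu(\pi)\,\mathrm P\{\tau(a)=\tau(0)\}.
$$

*(iii) We have $0<\chi<\infty$ and $\nu(\pi)\le C$. If $\pi$ is not a point mass, then $\nu(\pi)>0$. Dilating $\pi$ by a factor $t$ multiplies $\nu(\pi)$ by $|t|$.*

### A.3 Fluctuations of the Overfitting Term

Put $\gamma=1/(100p)$. For $\|h\|\le n^{4/9}\delta_n$, let
$$
Z_n(h)=n^{-1/9}\big\{Q(n^{-4/9}h)-Q(0)-\mathrm E[Q(n^{-4/9}h)-Q(0)]\big\}.
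$$
Given $h$ and $\tilde h$, write $\Delta(u)=K(u,n^{-4/9}h)-K(u,n^{-4/9}\tilde h)$.

**Lemma 5** (Covariances). *For large $n$, whenever $\|h\|\vee\|\tilde h\|\le n^\gamma$ and $\|h-\tilde h\|\ge n^{-\gamma}$,*
$$
n^{-2/9}\iint_{\mathcal U_n^2}|\mathrm{Cov}(\Delta(u),\Delta(\tilde u))|\,\omega(u)\omega(\tilde u)\,du\,d\tilde u\le C\|h-\tilde h\|.
$$
*For fixed $h$ and $\tilde h$, $\mathrm{Var}\{Z_n(h)-Z_n(\tilde h)\}\to\kappa(h-\tilde h)$.*

**Lemma 6** (Weak convergence). *The process $\mathbb Z$ of Theorem 1 exists, and $Z_n\rightsquigarrow\mathbb Z$ uniformly on compact sets. Moreover,*
$$
\lim_{r\to\infty}\limsup_{n\to\infty}\mathrm P\big\{|Z_n(h)|>2\|h\|\text{ for some }r\le\|h\|\le n^{4/9}\delta_n\big\}=0.
$$

## B Proofs for Section 3 (Main Results)

**Proof. (Proof of Theorem 1)** Since $f(u\mid z)>0$, the law of $z_i$ given $u_i=u$ is equivalent to its marginal law. Hence $\Sigma(u)$ is positive definite, and $\pi_{u,h}$ is not a point mass for $h\ne0$. The integrals defining $V$ and $\kappa$ converge because $f$ decays exponentially and $\omega$, $\rho$ and $1/\rho$ grow at most polynomially. Thus $V$ is positive definite, and Lemma 4(iii) gives the stated properties of $\kappa$.

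By self-similarity, $\mathrm E\sup_{\|h\|\le r}|\mathbb Z(h)|=Cr^{1/2}$. Markov's inequality and the Borel–Cantelli lemma along dyadic $r$ show that $\mathbb M(h)\to-\infty$ as $\|h\|\to\infty$. A continuous Gaussian process on $\mathbb R^p$ whose increments all have positive variance has almost surely at most one maximizer [18, Lemma 2.6]. So $h^*$ is well defined.

Along a line through any fixed $h_0$, the process $\mathbb M-\mathbb M(h_0)$ is a nondegenerate Brownian motion with smooth drift. It almost surely takes positive values. Hence $\mathrm P(h^*=h_0)=0$, and taking $h_0=0$ gives $\mathbb M(h^*)>0$.

Let $\mathbb M_n(h)=n^{-1/9}\{L_n(\beta_0+n^{-4/9}h)-L_n(\beta_0)\}$ and $\hat h=n^{4/9}(\hat\beta-\beta_0)$. By Lemma 2(i), $\|\hat h\|\le n^{4/9}\delta_n$ w.o.p. Since $1/12<1/9$, Lemmas 2(ii) and 3 give
$$
\sup_{\|h\|\le n^{4/9}\delta_n}|\mathbb M_n(h)-Z_n(h)+h'Vh/2|=o_{\mathrm P}(1).
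$$
Because $\mathbb M_n(\hat h)\ge0$, the second assertion of Lemma 6 implies $\hat h=O_{\mathrm P}(1)$. The first assertion gives $\mathbb M_n\rightsquigarrow\mathbb M$ uniformly on compact sets.

Consider any subsequential weak limit of $(\mathbb M_n,\hat h)$. Its second coordinate maximizes its first, and hence equals $h^*$. Therefore $(\hat h,\mathbb M_n(\hat h))\rightsquigarrow(h^*,\mathbb M(h^*))$. $\square$

**Proof. (Proof of Corollary 1)** Parts (i) and (ii) follow because $h^*\ne0$ and $\mathbb M(h^*)>0$ almost surely. If $p=1$, then $\mathbb Z$ has the law of $\kappa(1)^{1/2}B$, and Brownian scaling gives (iii). $\square$

## C Auxiliary Inequalities

**Lemma 7** (Uniform deviations). *Let $W_1,\dots,W_k$ be i.i.d., with $k\le2n$. Let $\mathcal G$ be a suitably measurable class of functions bounded by $M$. Suppose that its $L^2$ covering numbers at radius $eM$ are at most $(C/e)^C$, for $0<e\le 1$ and every probability measure. Then w.o.p., for all $\varphi\in\mathcal G$,*
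$$
\Big|\sum_{i\le k}\{\varphi(W_i)-\mathrm E\varphi\}\Big|\le\Lambda\{M+(k\,\mathrm E\varphi^2)^{1/2}\}.
$$

This follows from Corollary 5.1 of [7] and the concentration inequality of [6], applied to the $O(\log n)$ classes $\{\varphi:\mathrm E\varphi^2\le2^jM^2/k\}$. By conditioning on $n^*$ and using $|n^*-n|\le\Lambda\sqrt n$ w.o.p., the bound with $k=n$ also holds for $\sum_{i\le n^*}\varphi(W_i)-n\mathrm E\varphi$.

We apply the lemma to functions $(\xi-a)(1_A-1_{\tilde A})$ with $|a|\le\Lambda$. Here $\xi$ is one of $y_i,\epsilon_i,F_0(u_i),\sigma^2(u_i)$. The sets are intersections of a bounded number of half-spaces in the covariates, possibly augmented by a fixed discretization of $z_i$. These classes are of VC type. Truncation to $|u_i|\vee|\epsilon_i|\le T_n$ leaves the sums unchanged w.o.p. and changes their means by $o(1)$. We may therefore take $M=\Lambda$.

**Lemma 8** (Sakhanenko [24]). *Let $\xi_1,\dots,\xi_k$ be independent and centered, with $a\,\mathrm E[|\xi_i|^3e^{a|\xi_i|}]\le\mathrm E\xi_i^2$ for some $a>0$. Put $\Gamma_j=\sum_{i\le j}\mathrm E\xi_i^2$. On an extended space there is a Brownian motion $W$ such that, for a universal $c>0$,*
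$$
\mathrm E\exp\Big\{ca\max_{j\le k}\Big|\sum_{i\le j}\xi_i-W(\Gamma_j)\Big|\Big\}\le1+a\Gamma_k^{1/2}.
$$

**Lemma 9** (Orey [23]). *Let $(\xi_{nj})_j$ be a centered 1-dependent triangular array. If $\sum_j\mathrm E\xi_{nj}^2=O(1)$, $\sum_j\mathrm E\xi_{nj}^4\to0$ and $\mathrm{Var}(\sum_j\xi_{nj})\to s^2$, then $\sum_j\xi_{nj}\rightsquigarrow N(0,s^2)$.*

**Lemma 10** (Brownian facts).

*(i) The maximizer $\tau(0)$ is almost surely unique, $\mathrm P(|\tau(0)|>t)\le Ce^{-ct^3}$, and the corresponding maximum has all moments.*

*(ii) For $k,x\ge0$, $\mathrm P\{\sup_{0\le t\le1}(B(t)-kt)\le x\}\le(1+2k)x$.*

*(iii) Let $\tau$ maximize $B$ on a compact interval. Given $\tau$, the paths $B(\tau)-B(\tau\pm\cdot)$, run up to the endpoints, are independent. Their laws are absolutely continuous with respect to those of Bessel(3) processes of the same durations.*

*(iv) Almost surely, $\mathcal R(t)/|t|^{1/3}\to\infty$ as $|t|\to\infty$, and $\mathcal R(t)/|t|\to\infty$ as $t\to0$.*

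*(v) Put $\mathcal R_\eta=\eta^{-1/2}\mathcal R(\eta\,\cdot)$. For integrable $\varphi_1$ and bounded measurable $\varphi_2$, $\mathrm E[\varphi_1(\mathcal R)\varphi_2(\mathcal R_\eta)]\to\mathrm E\varphi_1(\mathcal R)\,\mathrm E\varphi_2(\mathcal R)$ as $\eta\downarrow0$.*

For (i), see [12]. The probability in (ii) equals $\Phi(k+x)-e^{-2kx}\Phi(k-x)$, where $\Phi$ is the standard normal distribution function. Part (iii) combines [9] and [16]. Part (iv) follows from [11] and time inversion. Part (v) holds because scaling acts as a time shift on the Ornstein–Uhlenbeck process $e^{-t/2}B(e^t)$, which is mixing in any dimension.

## D Proofs for Section A.1

**Proof. (Proof of Lemma 1)** Write $F_i=F(x_i+z_i'\beta)$. Integrating $\partial_am$ gives, with the value $-\infty$ allowed,
$$
\sum_i\{m(y_i,F_i)-m(y_i,F_0(u_i))\}=\int\sum_i(y_i-a)[1\{F_i>a\}-1\{F_0(u_i)>a\}]\,w(a)\,da.
$$
For each $a$, the set $\{i:F_i>a\}$ has the form $\{i:x_i+z_i'\beta>t\}$. Let $A(a)$ be the smallest set of this form that maximizes $\sum_{i\in A}(y_i-a)$.

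The candidate sets are totally ordered, and increasing $a$ penalizes larger sets more. So $A(a)$ shrinks as $a$ grows. The values $F_i=\sup\{a:i\in A(a)\}$ are therefore nondecreasing in the index, lie in $[\min_i y_i,\max_i y_i]$, and maximize the integrand for almost every $a$. Hence the maximum over $F$ can be taken inside the integral.

By Condition M(iii), the maximized integrand vanishes outside the closure of the range of $F_0$. The substitution $a=F_0(u)$ gives (2). $\square$

**Proof. (Proof of Lemma 2)** All random bounds below hold w.o.p., simultaneously in their arguments.

Step 1. (A global bound.) For $|u|\le T_n$, put $\ell=(1+N(u))^{-1/3}$. Since $\iota_i\cdot(u_i-u)\le0$,
$$
\mathcal D(u,s,\theta):=-\mathrm ES(u,s,\theta)=n\mathrm E[|F_0(u_i)-F_0(u)|\,|\iota_i|].
$$
Suppose that $|u_i|\le T_n$ and $|u_i-u|>\ell/T_n$. Integrating $g$ over the interval of length $\ell/T_n$ that runs from $u_i$ toward $u$, and using (3), gives
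$$
\sigma^2(u_i)\le\Lambda\ell^{-1}|F_0(u_i)-F_0(u)|.
$$
The region $|u_i-u|\le\ell/T_n$ contributes at most $CN\ell\le C\ell^{-2}$ to $n\mathrm E\sigma^2(u_i)$. The region $|u_i|>T_n$ is negligible, and $|F_0|\le\Lambda$ elsewhere. Consequently,
$$
n\mathrm E[\{y_i-F_0(u)\}^2\iota_i^2]\le\Lambda(\ell^{-2}+\mathcal D/\ell).
$$
Lemma 7 and the arithmetic–geometric mean inequality now yield
$$
|S+\mathcal D|\le\mathcal D/2+\Lambda/\ell. \tag{4}
$$

Step 2. (Extreme levels.) For $u\ge T_n$, all indicators $1\{u_i>u\}$ vanish. Thus $H(u,\theta)=\max_A\sum_{i\in A}\{y_i-F_0(u)\}\ge0$, with $A$ as in the previous proof. By (4), $H(T_n,\theta)\le\Lambda$.

For LS, $H$ is nonincreasing on this range and vanishes once $F_0(u)\ge\max_iy_i$. Hence $\int_{T_n}^\infty H\omega\le\Lambda$. For ML, $H/(1-F_0)$ is nonincreasing, so with $a_n=F_0(T_n)$,
$$
\int_{T_n}^\infty H\omega\le\frac{H(T_n,\theta)}{1-a_n}\int_{a_n}^1\frac{da}{a}\le\Lambda.
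$$
The range $u\le-T_n$ is symmetric.

Step 3. (Preliminary rate.) Condition D(ii) implies that $f(u\mid z)\ge c$ for $|u|\le2$, uniformly in $z$. For $|u|\le1$ and $\theta\in\mathcal B-\beta_0$, it follows that
$$
\mathcal D(u,s,\theta)\ge cn\,\mathrm E[\{s-v_i(u)'\theta\}^2\wedge1]\ge cn\|\theta\|^2.
$$
The last inequality uses the boundedness of $v_i(u)'\theta$ and Condition D(i). Since $H(u,0)\ge0$, Lemma 1, (4) and Step 2 give
$$
L_n(\beta_0+\theta)-L_n(\beta_0)\le\Lambda n^{1/3}-cn\|\theta\|^2.
$$
This proves (i) for large $C_0$.

Step 4. (Localization.) Let $\|\theta\|\le\delta_n$ and $|u|\le T_n$. By (3), $\mathcal D(u,0,\theta)\le\Lambda N\delta_n^2\le\Lambda/\ell$. So (4) gives
$$
-\Lambda/\ell\le S(u,0,\theta)\le H(u,\theta)\le\Lambda/\ell.
$$
Together with Step 2, this shows that the levels outside $\mathcal U_n$ contribute $O(\Lambda n^{1/12})$ to (2).

If $u\in\mathcal U_n$ and $|s|>b$, then $|s-v_i(u)'\theta|\ge b/2$. Hence
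$$
\mathcal D\ge cN\rho b^2\ge(\log n)^{2C_1}/(\Lambda\ell).
$$
None of the factors $\Lambda$ so far depends on $C_1$. For large $C_1$, (4) therefore restricts the maximum defining $H$ to $|s|\le b$.

Step 5. (Use of orthogonality.) For $u\in\mathcal U_n$, $|s|\le b$ and $\|\theta\|\le\delta_n$, relations (3) and (1) give
$$
\begin{aligned}
\mathcal D(u,s,\theta)&=n\mathrm E\int_0^{s-v_i(u)'\theta}\{F_0(u+r)-F_0(u)\}f(u+r\mid z_i)\,dr\\
&=\tfrac12N\rho\{s^2+\theta'\Sigma(u)\theta\}+O(\Lambda Nb^3).
\end{aligned}
$$
Here $Nb^3\le\Lambda$. Also,
$$
n\mathrm E[\{F_0(u_i)-F_0(u)\}^2\iota_i^2]\le Cnfg^2b^3\le\Lambda.
$$
By Lemma 7, $\sum_{i\le n}\{F_0(u_i)-F_0(u)\}\iota_i=-\mathcal D+O(\Lambda)$.

The sums $\sum_{i\le n}\epsilon_i\iota_i$ and $\mathcal E$ differ by at most $\Lambda\sqrt n$ centered terms. The total variance of these terms is at most $\Lambda n^{-1/2}Nb\le\Lambda n^{1/6}$. By Lemma 7, applied given $n^*$, the difference is $O(\Lambda n^{1/12})$. Therefore
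$$
H(u,\theta)=K(u,\theta)-\tfrac12nf(u)g(u)\,\theta'\Sigma(u)\theta+O(\Lambda n^{1/12}).
$$
Integrate this against $\omega$ over $\mathcal U_n$. The part of $n\theta'V\theta$ that comes from $\mathcal U_n^c$ is at most $\Lambda n^{1/4}\delta_n^2$, so (ii) follows. $\square$

**Proof. (Proof of Lemma 3)** Fix $u\in\mathcal U_n$ and $\theta$, and put $r_i=u_i-u+v_i(u)'\theta$. These values are almost surely distinct. Given $n^*$ and the covariates, $\mathcal E(u,s,\theta)-\mathcal E(u,0,\theta)$ is a two-sided partial sum process of independent errors, ordered by $r_i$.

Let $\Gamma(s)$ be the sum of $\sigma^2(u_i)$ over those $i\le n^*$ with $r_i$ between $0$ and $s$, taken with the sign of $s$. Lemma 8, applied conditionally on each side of zero, gives a two-sided Brownian motion $W$ such that w.o.p.
$$
\mathcal E(u,s,\theta)-\mathcal E(u,0,\theta)=W(\Gamma(s))+O(\Lambda),\qquad|s|\le b.
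$$
By (3) and Lemma 7, w.o.p.
$$
\Gamma(s)=Ns+O(\Lambda\{Nb^2+(Nb)^{1/2}\})=Ns+O(\Lambda N^{1/3}).
$$
Since $|Ns|\le\Lambda N^{2/3}$, it follows that $N\rho s^2=\rho\Gamma(s)^2/N+O(\Lambda)$.

The jumps of $\Gamma$ are bounded by $C$, and its values extend beyond $\pm Nb/2$. The maximizer of $W(t)-\rho t^2/(2N)$ has the law of $N\lambda\tau(0)$, so it lies in $[-Nb/2,Nb/2]$ w.o.p. On $[-2Nb,2Nb]$, this process oscillates by at most $\Lambda$ over intervals of length $C$, w.o.p. Hence, w.o.p.,
$$
K(u,\theta)=\mathcal E(u,0,\theta)+\max_{t\in\mathbb R}\{W(t)-\rho t^2/(2N)\}+O(\Lambda).
$$
The first term has mean zero, and the law of the second does not depend on $\theta$. Taking expectations and integrating over $\mathcal U_n$ completes the proof. $\square$

## E Proofs for Section A.2

**Proof. (Proof of Lemma 4)** Let $\tau_\eta(a)$ be the maximizer of $X_{a,\eta}$. Then $\tau_\eta(a)-a$ has Chernoff's distribution, and we may take $\tau(a)=\tau_0(a)$. Translation invariance of $\mathbb W$ gives the stationarity of $D_\eta$. Its mean is zero because $B_\eta-B_\eta(0)$ has the law of $B_0$ and $\mathrm EB_\eta(0)=0$.

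Step 1. (Fourth moment.) We have
$$
(B_\eta-B_0)(\tau_0(0))\le D_\eta(0)\le(B_\eta-B_0)(\tau_\eta(0)).
$$
The change of variables $(r,x)\mapsto(r+\eta x,-x)$ interchanges the two processes up to a common constant, and reflects $\pi$. It therefore suffices to bound $Y=|(B_\eta-B_0)(\tau(0))|$.

Fix an integer $k\ge1$ and an interval $J=[j\eta,(j+1)\eta]$ that meets $[-k,k]$. Put $J^+=[(j-1)\eta,(j+2)\eta]$ and
$$
O_J=\sup_J|B_\eta-B_0|+\sup_{t,\tilde t\in J^+}|X_{0,0}(t)-X_{0,0}(\tilde t)|.
$$
This variable depends only on the noise in $J^+\times[-1,1]$. Since $\mathrm{Var}\{B_\eta(t)-B_0(t)\}\le\eta$, Brownian maximal inequalities give $\|O_J\|_{10}\le Ck\eta^{1/2}$.

On the event $\{\tau(0)\in J\}$ we have $Y\le O_J$. On the same event, $X_{0,0}$ cannot rise by more than $O_J$ when followed outward for unit time from either endpoint of $J^+$. The two outward paths are independent of each other and of $O_J$. Each is a Brownian motion with drift at least $-Ck$. Lemma 10(ii) gives
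$$
\mathrm E[Y^81\{\tau(0)\in J\}]\le Ck^2\,\mathrm EO_J^{10}\le Ck^{12}\eta^5.
$$
Summing over the at most $Ck/\eta$ intervals gives $\mathrm E[Y^81\{|\tau(0)|\le k\}]\le Ck^{13}\eta^4$. By the Cauchy–Schwarz inequality and Lemma 10(i),
$$
\mathrm EY^4\le\sum_{k\ge1}(Ck^{13}\eta^4)^{1/2}\,\mathrm P(|\tau(0)|\ge k-1)^{1/2}\le C\eta^2.
$$

Step 2. (Decay of covariances.) By Step 1 and stationarity, we may assume $a\ge4$. Compute $D^*(0)$ in the same way as $D_\eta(0)$, after replacing the noise on $\{r>a/2\}$ by an independent copy. Compute $D^*(a)$ after replacing the noise on $\{r\le a/2\}$ by another independent copy. These two variables are independent and have the law of $D_\eta(0)$.

They coincide with $D_\eta(0)$ and $D_\eta(a)$ unless one of the eight maximizers involved is at distance at least $a/2-1$ from the center of its parabola. That event has probability at most $Ce^{-ca^3}$. Hölder's inequality and Step 1 complete the proof of (i).

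Step 3. (The limit near one maximum.) Define
$$
\zeta_\eta(t)=B_\eta(t)-\int B_0(t-\eta x)\,\pi(dx).
$$
Its white noise integrand is $1\{r+\eta x\le t\}$ minus the $\pi$-average of that indicator. Hence $\zeta_\eta$ is stationary and independent of $B_0$. If $\Pi$ is the distribution function of $\pi$, the covariance of $\eta^{-1/2}\zeta_\eta(\eta\,\cdot)$ at lag $t\ge0$ is
$$
\int\Pi(r)\{1-\Pi(r+t)\}\,dr=\iint(x-\tilde x-t)_+\,\pi(dx)\,\pi(d\tilde x).
$$
So this rescaled process has the law of $\zeta$.

Fix $a$ and a compact interval $I$. Let $\tau_I$ maximize $X_{a,0}$ on $I$, and put
$$
D^I_\eta(a)=\max_IX_{a,\eta}-\max_IX_{a,0}.
$$
By the Cameron–Martin theorem, the increments of $X_{a,0}$ on $I$ have a law equivalent to Wiener measure. In particular, $\tau_I$ is almost surely unique and interior.

Set $R(t)=X_{a,0}(\tau_I)-X_{a,0}(\tau_I+t)$ for $\tau_I+t\in I$. Continue both branches as Bessel(3) processes, using independent randomness. By Lemma 10(iii), the law of $R$ is absolutely continuous with respect to that of $\mathcal R$. Put
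$$
R_\eta=\eta^{-1/2}R(\eta\,\cdot),\qquad \tilde\zeta_\eta=\eta^{-1/2}\zeta_\eta(\tau_I+\eta\,\cdot).
$$
The process $\tilde\zeta_\eta$ has the law of $\zeta$ and is independent of $(B_0,R)$.

Let $\xi$ be a bounded function of $B_0$, and let $\varphi$ be bounded and measurable. Integrate out $\tilde\zeta_\eta$ and apply Lemma 10(v), with $\varphi_1$ equal to $\mathrm E[\xi\mid R]$ times the density of the law of $R$. This gives
$$
\mathrm E[\xi\,\varphi(R_\eta,\tilde\zeta_\eta)]\to\mathrm E\xi\ \mathrm E\varphi(\mathcal R,\zeta). \tag{5}
$$

Suppose that $\tau_I+\eta t$ lies in $I$ at distance at least $\eta$ from its endpoints. Since $\pi$ is centered,
$$
\frac{X_{a,\eta}(\tau_I+\eta t)-X_{a,0}(\tau_I)}{\eta^{1/2}}
=\tilde\zeta_\eta(t)-\int R_\eta(t-x)\,\pi(dx)+\eta^{3/2}\int x^2\,\pi(dx). \tag{6}
$$
A continuous stationary Gaussian process is almost surely $O(\sqrt{\log|t|})$ at infinity. By Lemma 10(iv), the process defining $\Psi_\pi$ therefore tends to $-\infty$. By (5), the maximizers over $\mathbb R$ of the right side of (6) are $O_{\mathrm P}(1)$.

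The maximizer of $X_{a,\eta}$ on $I$ converges in probability to $\tau_I$, since $\sup_I|B_\eta-B_0|\to0$ in probability. Thus, with probability tending to one, both sides of (6) attain their maxima in the region where (6) is valid. It follows that the maximizer of $X_{a,\eta}$ on $I$ is $\tau_I+O_{\mathrm P}(\eta)$, and that for bounded Lipschitz $\varphi$,
$$
\mathrm E[\xi\,\varphi(\eta^{-1/2}D^I_\eta(a))]\to\mathrm E\xi\ \mathrm E\varphi(\Psi_\pi). \tag{7}
$$

The global maximizers are tight uniformly in $\eta$. Letting $I$ increase shows that $\tau_\eta(a)=\tau(a)+O_{\mathrm P}(\eta)$ and that (7) also holds for $D_\eta(a)$. Step 1 provides uniform integrability. Hence $\mathrm E\Psi_\pi=0$ and $\nu(\pi)\le C$.

Step 4. (Two levels.) Since $X_{a,\eta}(t)=X_{0,\eta}(t)+2at-a^2$,
$$
2a\tau_\eta(0)-a^2\le\max X_{a,\eta}-\max X_{0,\eta}\le2a\tau_\eta(a)-a^2.
$$
On the event $G=\{\tau(a)=\tau(0)\}$, Step 3 therefore gives $D_\eta(a)-D_\eta(0)=O_{\mathrm P}(\eta)$. By (7) and uniform integrability,
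$$
\eta^{-1}\mathrm E[1_GD_\eta(0)D_\eta(a)]\to\nu(\pi)\mathrm P(G).
$$

The complement of $G$ can be partitioned into countably many $B_0$-measurable events of the following kind. On each of them, $\tau(0)$ and $\tau(a)$ lie in the interiors of two fixed disjoint compact intervals $I$ and $\tilde I$. On such an event, $(D_\eta(0),D_\eta(a))=(D^I_\eta(0),D^{\tilde I}_\eta(a))$ except with probability $o(1)$.

For small $\eta$, the latter two variables depend on the noise in fixed disjoint neighborhoods of $I$ and $\tilde I$. Consider products $\xi=\xi_1\xi_2\xi_3$ of bounded functions of the increments of $B_0$ in these two neighborhoods and in their complement. Independence and (7) give, for bounded Lipschitz $\varphi_1,\varphi_2$,
$$
\mathrm E[\xi\,\varphi_1(\eta^{-1/2}D^I_\eta(0))\,\varphi_2(\eta^{-1/2}D^{\tilde I}_\eta(a))]
\to\mathrm E\xi\ \mathrm E\varphi_1(\Psi_\pi)\ \mathrm E\varphi_2(\Psi_\pi).
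$$
Such products span a dense subspace of $L^1(\sigma(B_0))$, so this convergence holds for every bounded $\xi$.

Since $\mathrm E\Psi_\pi=0$, each event of the partition contributes $o(1)$ to $\eta^{-1}\mathrm E[D_\eta(0)D_\eta(a)]$. The variables $\eta^{-1}D_\eta(0)D_\eta(a)$ are bounded in $L^2$, so the whole complement of $G$ contributes $o(1)$. This proves (ii).

Step 5. (The constants.) Lemma 10(i) gives $\chi<\infty$. Next, combine Lemma 10(iii) and (iv) near the maximum with uniqueness of the maximum and the parabolic decay at infinity. They give a random $k>0$ such that
$$
X_{0,0}(\tau(0))-X_{0,0}(\tau(0)+t)\ge k|t|\quad\text{for all }t.
$$
Thus $\tau(a)=\tau(0)$ for $|a|<k/2$, and $\chi>0$.

If $\pi$ is not a point mass, then $\mathrm{Var}\,\zeta(0)>0$. In that case $\Psi_\pi\ge\zeta(0)-\int\mathcal R(-x)\,\pi(dx)$ is positive with positive probability, so $\nu(\pi)>0$. The dilation property follows by scaling and reflecting $\zeta$ and $\mathcal R$. $\square$

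## F Proofs for Section A.3

Write $\theta=n^{-4/9}h$, $\tilde\theta=n^{-4/9}\tilde h$ and $\delta=\|\theta-\tilde\theta\|$. Both proofs use the following two observations.

First, Lemma 7 and (3) show that w.o.p., for all $u\in\mathcal U_n$ and $\|\theta\|\vee\|\tilde\theta\|\le\delta_n$,
$$
|\Delta(u)|\le\sup_{|s|\le b}|\mathcal E(u,s,\theta)-\mathcal E(u,s,\tilde\theta)|\le\Lambda\{1+(N(u)\delta)^{1/2}\}. \tag{8}
$$

Second, $K(u,\cdot)$ depends only on the observations with $|u_i-u|\le2b(u)$. On $\mathcal U_n$ we have $b\le\Lambda n^{-1/12}$. By (3), $b(\tilde u)/b(u)\to1$ uniformly over $|u-\tilde u|\le n^{-1/13}$. So the windows at $u$ and $\tilde u$ are disjoint whenever $|u-\tilde u|>5b(u)$. Since $n^*$ is Poisson, observations in disjoint windows are independent.

**Proof. (Proof of Lemma 5)** Here $\delta\ge n^{-4/9-\gamma}$, and we must evaluate the double integral up to an error $o(n^{2/3}\delta)$.

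Step 1. (Removing the tails.) By (8) and the independence just noted, the levels $|u|>(\log n)^{1/4}$ contribute at most
$$
\Lambda\int_{\mathcal U_n\cap\{|u|>(\log n)^{1/4}\}}N^{-1/3}(1+N\delta)\,du
\le\Lambda+\Lambda n^{2/3}\delta\,e^{-c(\log n)^{1/4}}=o(n^{2/3}\delta).
$$
Now fix $|u|\le(\log n)^{1/4}$. Regularity gives $N(u)\ge cne^{-Cu^2}=n^{1-o(1)}$. We need only consider $|\tilde u-u|\le5b$, and all such $\tilde u$ belong to $\mathcal U_n$. Below, $N,b,\rho,\lambda$ are evaluated at $u$.

Step 2. (Gaussian coupling.) Put $e_n=n^{5/18-3\gamma/2}$, so that $e_n\le n^{-\gamma}(n\delta)^{1/2}$. Cover the support of $z_i$ by $J\le Cn^{4p\gamma}=Cn^{1/25}$ disjoint cubes of side $n^{-4\gamma}$. Let $\bar z$ denote the center of the cube containing $z$.

For $\vartheta\in\{\theta,\tilde\theta\}$ and $|s|\le2b$, replace $v_i(\tilde u)$ by $\bar z_i-\mu(u)$ in $\mathcal E(\tilde u,s,\vartheta)$. Given $z_i$, this changes the indicator only for $u_i$ in an interval of length at most $Cn^{-4\gamma}\|\vartheta\|\le Ce_n^2/n$. By Lemma 7, the change in $\mathcal E$ is uniformly $O(\Lambda e_n)$ w.o.p.

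After this replacement, $\mathcal E$ is a sum over $j\le J$ of one increment of each of the processes
$$
P_j(r)=\sum_{i\le n^*}\epsilon_i1\{z_i\in\text{cube }j,\ 0<u_i-u+9b\le r\},\qquad0\le r\le18b.
$$
Let $\Gamma_j(r)$ be the corresponding sum of conditional variances, and let $p_j=\mathrm P(z_i\in\text{cube }j\mid u_i=u)$. By (3) and Lemma 7, $\Gamma_j(r)=Np_jr+O(\Lambda n^{1/3})$ w.o.p.

Apply Lemma 8 in each cube, given $n^*$ and the covariates, and then use the Brownian modulus of continuity. This gives independent Brownian motions $W_j$ such that, uniformly and w.o.p.,
$$
P_j(r)=W_j(Np_jr)+O(\Lambda n^{1/6}).
$$
The total error is at most $J\Lambda n^{1/6}\le\Lambda e_n$.

On an extended space, take a white noise $\mathbb V$ with intensity $N\,dr\,\mathrm P(dz\mid u_i=u)$ whose mass on $(u-9b,u-9b+r]\times\text{cube }j$ is $W_j(Np_jr)$. Now change $\bar z$ back to $z$ in the resulting Gaussian integral. The difference is a Gaussian process in $\tilde u+s$. Its variance is at most $Ce_n^2$, and the variance of an increment is at most $4N$ times the length of the increment. It is therefore uniformly $O(\Lambda e_n)$ w.o.p. We conclude that, uniformly and w.o.p.,
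$$
\mathcal E(\tilde u,s,\vartheta)=\int[1\{r+(z-\mu(u))'\vartheta>\tilde u+s\}-1\{r>\tilde u\}]\,d\mathbb V+O(\Lambda e_n). \tag{9}
$$

Step 3. (Rescaling.) Insert (9) in the definition of $K(\tilde u,\vartheta)$. Replacing $N(\tilde u)\rho(\tilde u)$ by $N\rho$ costs $O(\Lambda Nb^3)=O(\Lambda)$. By Lemma 10(i), the restriction $|s|\le b(\tilde u)$ can then be dropped w.o.p.

Use the coordinates
$$
\frac{r+(z-\mu(u))'\tilde\theta-u}{\lambda}\qquad\text{and}\qquad x=\frac{(z-\mu(u))'(\theta-\tilde\theta)}{C_z\delta}.
$$
In these coordinates, $-(N\lambda)^{-1/2}\mathbb V$ is a white noise as in Section A.2, with $\pi$ the conditional law of $x$ given $u_i=u$. This law is centered by (1). The definition of $\lambda$ gives $N\rho\lambda^2/2=(N\lambda)^{1/2}$. Additive terms common to $\theta$ and $\tilde\theta$ cancel in $\Delta$. Hence, with $\eta=C_z\delta/\lambda=o(1)$,
$$
\big\|\Delta(\tilde u)-(N\lambda)^{1/2}D_\eta((\tilde u-u)/\lambda)\big\|_2\le\Lambda e_n.
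$$
Together with (8), this yields
$$
\mathrm{Cov}(\Delta(u),\Delta(u+\lambda a))=N\lambda\,\mathrm E[D_\eta(0)D_\eta(a)]+O(\Lambda n^{1-\gamma}\delta),\qquad|a|\le5b/\lambda.
$$

Step 4. (Integration.) Since $b=n^{-1/3+o(1)}$, the remainder integrates to $n^{2/3-\gamma+o(1)}\delta=o(n^{2/3}\delta)$. For the main term, note that $d\tilde u=\lambda\,da$, that $\omega(\tilde u)/\omega(u)\to1$ uniformly, and that
$$
N\lambda^2\eta=C_z\delta\,n^{2/3}\{2f(u)\sigma^4(u)/g(u)\}^{2/3}.
$$
By Lemma 4(i), the absolute value of the main integrand is at most
$$
Cn^{2/3}\delta\,\omega(u)^2\{f(u)\sigma^4(u)/g(u)\}^{2/3}e^{-c|a|},
$$
which is integrable in $(u,a)$. Since $n^{2/3}\delta=n^{2/9}\|h-\tilde h\|$, the first assertion follows.

For fixed $h\ne\tilde h$ and fixed $u$, the law $\pi$ does not depend on $n$, while $\eta\to0$ and $b/\lambda\to\infty$. Also $C_z\|h-\tilde h\|\nu(\pi)=\nu(\pi_{u,h-\tilde h})$. Lemma 4(ii) and dominated convergence give the second assertion. $\square$

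**Proof. (Proof of Lemma 6)**

Step 1. (Blocks.) Partition $\mathcal U_n$ from left to right into sets $I_j=\mathcal U_n\cap[t_j,t_j+10b(t_j))$, where $t_j$ is the infimum of the part not yet covered. By the second observation above, blocks whose indices differ by at least two use disjoint windows. Thus the variables $\xi_j=\int_{I_j}\Delta\,\omega$ are 1-dependent, jointly in $(h,\tilde h)$.

By (8), for each $q\ge2$ and $\delta\le2\delta_n$,
$$
\max_j\|\xi_j\|_q\le\Lambda(1+n^{1/6}\delta^{1/2})\le\Lambda,\qquad
\sum_j\|\xi_j\|_q^2\le\Lambda(1+n^{2/3}\delta). \tag{10}
$$
Apply Rosenthal's inequality separately to the even and the odd blocks:
$$
\Big\|\sum_j(\xi_j-\mathrm E\xi_j)\Big\|_q\le C\Big(\sum_j\mathrm{Var}\,\xi_j\Big)^{1/2}+C\Big(\sum_j\|\xi_j\|_q^q\Big)^{1/q}.
$$
On the whole domain of $Z_n$, (10) now gives
$$
\|Z_n(h)-Z_n(\tilde h)\|_q\le\Lambda(n^{-1/9}+\|h-\tilde h\|^{1/2}). \tag{11}
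$$
In the range of Lemma 5, $\sum_j\mathrm{Var}\,\xi_j\le Cn^{2/3}\delta$. For $q>2$, the second Rosenthal term is at most $\Lambda(n^{2/3}\delta)^{1/q}$, which is of smaller order than $(n^{2/3}\delta)^{1/2}$. In that range we therefore have a bound with no logarithmic factor:
$$
\|Z_n(h)-Z_n(\tilde h)\|_q\le C\|h-\tilde h\|^{1/2}. \tag{12}
$$

Step 2. (Finite-dimensional limits.) Any fixed linear combination of values of $Z_n$ is a sum of centered 1-dependent block variables. By Lemma 5 and polarization, its variance converges and the sum of the block variances is bounded. By (10), the fourth moments of the blocks sum to at most $\Lambda n^{-2/9}$.

Lemma 9 gives Gaussian finite-dimensional limits with increment variance $\kappa$. Since $\kappa(h)\le C\|h\|$, the limit process has a continuous version $\mathbb Z$.

Step 3. (Small increments.) Take nested dyadic grids in $\mathbb R^p$: a fine grid with mesh in $[n^{-1},2n^{-1}]$ and a coarse grid with mesh in $[n^{-\gamma},2n^{-\gamma}]$. Rounding is always toward zero.

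By (8), rounding $h$ to the fine grid changes $Z_n(h)$ by at most $\Lambda n^{-1/9}$, uniformly and w.o.p. The domain of $Z_n$ contains polynomially many fine grid points. Apply (11) with large $q$, Markov's inequality and a union bound over these points. If $[h]$ denotes the rounding of $h$ to the coarse grid, this gives
$$
\sup_h|Z_n(h)-Z_n([h])|=o_{\mathrm P}(1). \tag{13}
$$

Step 4. (Tightness and growth.) Bound (12) applies to every pair of coarse grid points in the ball of radius $n^\gamma$. Take $q>2p$. Chaining [27, Theorem 2.2.4] gives asymptotic equicontinuity on the coarse grid within any fixed ball. It also gives
$$
\Big\|\max_{h=[h],\ \|h\|\le r}|Z_n(h)|\Big\|_q\le Cr^{1/2},\qquad1\le r\le n^\gamma.
$$
Equicontinuity, (13) and Step 2 prove the weak convergence.

Apply the last display to dyadic shells. The probability that $|Z_n(h)|>\|h\|$ at some coarse grid point with $r/2\le\|h\|\le n^\gamma$ is then at most $Cr^{-q/2}$. At each coarse grid point with $\|h\|>n^\gamma$, (11) bounds the same probability by $(\Lambda n^{-\gamma/2})^q$. For large $q$, the union bound over these points is $o(1)$. Together with (13), this proves the last assertion. $\square$
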